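\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Si}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\bw}{\bar w}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
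\numberwithin{equation}{section}

\begin{document}

\title[Infinitely many embedded CMC hypersurfaces]{Infinitely many embedded hypersurfaces of prescribed constant mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed Riemannian manifold of dimension between three and seven contains, for every $c>0$, infinitely many smooth, closed, embedded hypersurfaces of constant mean curvature $c$. The metric is arbitrary. This strengthens the theorem of Zhou and Zhu, which gives one almost embedded hypersurface, and it proves Zhou's twin bubble conjecture. The constant $c$ may be replaced by any smooth positive function.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The boundary of a domain $\Om$ in a closed Riemannian manifold $M^{n+1}$ has constant mean curvature (CMC) equal to $c$ exactly when $\Om$ is a critical point of
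\[ \mathcal A^c(\Om)=\Area(\partial\Om)-c\vol(\Om). \]
Zhou and Zhu \cite{ZZ19} built a min-max theory for this functional. They showed that for $3\le n+1\le7$ each value of $c$ is attained by a closed hypersurface which is \emph{almost embedded}: its sheets may touch, although they do not cross. Their theorem leaves open whether there is an embedded solution, and whether there is more than one solution. The existence of a second almost embedded solution is the \emph{twin bubble conjecture} of Zhou \cite{Zhou22}; see \cite{MZ24}, where it is also observed that no pair $(M,c)$ with only finitely many solutions is known. We settle these questions.

\begin{theorem}\label{T:A}
Let $M^{n+1}$ be a smooth, closed Riemannian manifold with $3\le n+1\le7$, and let $c>0$. Then $M$ contains infinitely many smooth, closed, connected, embedded hypersurfaces of constant mean curvature $c$. They can be chosen to bound domains, to have uniformly bounded area, and to be pairwise non-homeomorphic.
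\end{theorem}

\begin{remark}
For $c=0$, the existence of infinitely many embedded solutions is Song's theorem \cite{Song23}. Our hypersurfaces come from a different construction than that of \cite{ZZ19}, and we make no claim about the touching set of the hypersurface found there.
\end{remark}

We recall what was known. The existence theorem was extended to prescribed mean curvature functions by Zhou-Zhu \cite{ZZ20} and Bellettini-Wickramasekera \cite{BW20}. Bellettini-Workman \cite{BWo} obtained an embedded solution when the Ricci curvature is positive. In dimension three, Cheng-Zhou \cite{CZ} and Gaia-Li \cite{GL} found branched immersions of controlled genus for almost every $c$. On a general manifold, several solutions were known to exist for large $c$, by Pacard-Xu \cite{PX}, and for small $c$, by Dey \cite{Dey}. These results give finitely many solutions for each $c$. For generic metrics, Mazurowski-Zhou \cite{MZ24} proved that there are either infinitely many almost embedded solutions, or infinitely many half-volume CMC hypersurfaces of mean curvature less than $c$. By Theorem \ref{T:A} the first alternative always holds. Gaspar and Marx-Kuo \cite{GM} found infinitely many solutions for a class of prescribing functions in the presence of a strictly stable minimal hypersurface.

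Our solutions are \emph{doublings}: two copies of a minimal hypersurface joined by catenoidal necks. This method is due to Kapouleas; see \cite{KY,KM}. CMC doublings were constructed in symmetric settings by Ritor\'e \cite{Rit} and Butscher-Pacard \cite{BP}, and for small $c$ by Mazurowski \cite{Maz}. The work closest to ours in method is that of Chu-Stern \cite{CS}. They place the necks at minimizers of a Coulomb-type energy, and so obtain minimal doublings of index one minimal surfaces in generic three-manifolds. We take from them the variational, electrostatic view of the necks. In our setting the necks are only polynomially small in their number, and neither the minimal hypersurface nor the configuration of necks can be assumed nondegenerate.

\subsection{Doubling procedure}
Theorem \ref{T:A} is a consequence of the following statement.

\begin{theorem}\label{T:B}
Let $M$ be as in Theorem \ref{T:A} and let $c\in C^\infty(M)$ be positive. For every large integer $N$ there is a domain $\Om_N$ whose boundary is smooth, connected and embedded, has mean curvature $c$ with respect to the outward normal, and has first Betti number at least $N-1$. Moreover $\vol(\Om_N)\to0$, and every subsequence of $\{\partial\Om_N\}$ has a further subsequence converging as varifolds to a closed embedded minimal hypersurface with multiplicity two.
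\end{theorem}

Here is the idea. Consider a slab of half-thickness $w$ around a minimal hypersurface $\Si$, pierced by necks at $x_1,\dots,x_N$. To first order, its boundary has mean curvature $c$ when
\[ \Delta w=\sum_i q_i\de_{x_i}-c, \]
where $q_i\sim1/N$ is the flux of the $i$-th neck. The necks thus behave like repelling charges in a neutralizing background, and they must be in equilibrium. The proof has four parts:
\begin{itemize}
\item Find a finite dimensional family of hypersurfaces, called a \emph{block}, on which area has a critical point for homological reasons;
\item Define a function $F$ of a hypersurface in the block and of $N$ points on it;
\item Find a critical point at which $F$ increases in at most $d$ independent directions, with $d$ independent of $N$;
\item Show that at such a point the charges are well separated and of comparable size.
\end{itemize}

The main difficulty is that $\Si$ may be degenerate. One cannot then simply minimize the energy of the charges, and general equilibria need not be well separated. We therefore define $F$ on \emph{all} configurations. An isolated point in a moderate field carries a true neck, while every other point carries only a smeared charge. The bound $d$ then forces every point to carry a true neck. The reason is the one behind Earnshaw's theorem: the Coulomb kernel is harmonic, so a crowded equilibrium has many unstable directions.

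\subsection{Outline of the paper}
Section \ref{S:not} fixes notation and Section \ref{S:pre} contains three general lemmas. In Section \ref{S:block} we state the main theorem in terms of blocks and prove that blocks exist; only there is $n\le6$ used. Section \ref{S:F} constructs $F$. Section \ref{S:eq} treats Coulomb equilibria of bounded index in $\R^n$. In Section \ref{S:reg} we show that the min-max configurations give smooth hypersurfaces, and finish the proof.

\section{Notation}\label{S:not}

We assume that $(M^{n+1},g)$ is closed and connected and that $n\ge2$. Mean curvature is the sum of the principal curvatures. A \emph{domain} is a compact submanifold of codimension zero. It is \emph{proper} if it is neither empty nor $M$, and \emph{mean convex} if its boundary has strictly positive mean curvature for the outward normal. A \emph{minimal hypersurface} is smooth, closed, connected and embedded, and may be one-sided. Homology has $\mathbb Z_2$ coefficients.

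We fix a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. We also fix a smooth radial probability density $\eta$ on $\R^n$ which is positive exactly on the open ball $B_{1/2}$, and put $\eta_\theta=\theta^{-n}\eta(\cdot/\theta)$.

Bounds on second derivatives of a $C^{1,1}$ function on a Hilbert space are understood almost everywhere along segments. A $C^{1,1}$ function $F$ on a manifold is \emph{convex along} a subspace $P\subset T_p$ if, in a chart, $D^2F|_P$ is uniformly positive definite almost everywhere near $p$. If $p$ is critical, this does not depend on the chart. The same is true for bundle charts if $P$ is tangent to a fiber and $p$ is critical along that fiber.

\section{Preliminaries}\label{S:pre}

\subsection{Reduction near a compact set of minimal hypersurfaces}
We use a penalization in the manner of White \cite{White}. For $h\in C^\infty(M,\R^k)$ put $z(\Si)=\int_\Si h$. Let $\K$ be a set of minimal hypersurfaces which is compact in the smooth topology. We call $(h,\La)$, with $\La>0$, \emph{adapted to $\K$} if $z$ is injective on $\K$ and $\de^2\Area+\La|\de z|^2$ is positive definite on the normal fields of each $\Si\in\K$.

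\begin{lemma}\label{L:red}
Adapted pairs exist. Given one, there is a smooth family $\Si_\zeta$, defined for $\zeta$ near $z(\K)$, of strictly stable critical points of
\[ \Si\mapsto\Area(\Si)+\tfrac\La2|z(\Si)-\zeta|^2, \]
and every minimal hypersurface $\Si$ close to $\K$ equals $\Si_{z(\Si)}$. Let $a(\zeta)$ be the critical value and $\lambda(\zeta)=\La(z(\Si_\zeta)-\zeta)$. Then:
\begin{itemize}
\item[(i)] $da=-\lambda$, $a(\zeta)\ge\Area(\Si_\zeta)$, and $\Si_\zeta$ is minimal for $g_\zeta=(1+\lambda(\zeta)\cdot h)^{2/n}g$;
\item[(ii)] if $da(\zeta)=0$, then $\Si_\zeta$ is minimal for $g$, has area $a(\zeta)$, and has the same index and nullity as $D^2a(\zeta)$.
\end{itemize}
\end{lemma}
\begin{proof}
At a minimal $\Si$ we have $\de z(m)=\int_\Si\nabla_mh$, and the normal derivative of $h$ along $\Si$ is arbitrary. So finitely many functions make $\de^2\Area$ positive on $\ker\de z$, and then $\de^2\Area+\La|\de z|^2>0$ for large $\La$. This persists for nearby $\Si$ and when components are added to $h$, so by compactness one pair works on all of $\K$. The implicit function theorem gives a locally unique family near each $\Si\in\K$; in particular $z$ is locally injective on $\K$. Finitely many more components make $z$ injective, and then the local families patch together.

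Item (i) is immediate. For (ii), we have $D^2a(e,e)=\min_m\{\de^2\Area(m,m)+\La|\de z(m)-e|^2\}$. The form in braces is positive in $m$, so as a form in $(m,e)$ it has the index and nullity of $D^2a$. Substituting $e'=e-\de z(m)$ shows that it also has those of $\Si$.
\end{proof}

\subsection{A critical point lemma}
The next lemma is a version of the Wa\.zewski principle (see \cite{Conley}) with an index bound. Let $\mathcal B$ be a compact $d$-manifold with corners whose faces are divided into two groups, with unions $\mathcal B_+$ and $\mathcal B_-$. Take a smooth bundle over $\mathcal B$ with closed connected fiber $\Si$ of dimension at least two. Let $\mathcal X\to\mathcal B$ be the associated bundle with fiber $\Si^N$, equipped with a metric invariant under permutations of the $N$ points.

\begin{lemma}\label{L:top}
Suppose $H_*(\mathcal B,\mathcal B_+)\ne0$. Let $F\in C^{1,1}(\mathcal X)$ be permutation invariant, with gradient pointing strictly outward over the faces in $\mathcal B_+$ and strictly inward over those in $\mathcal B_-$. Then $F$ has a critical point, with fiber coordinate $x=(x_i)$, at which
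\begin{itemize}
\item[(a)] $F$ is not convex along any subspace of dimension $d+1$;
\item[(b)] if $x_i=x_j$ and $i\ne j$, then $F$ is not convex along the space of fiber directions $\xi$ with $\xi_i=-\xi_j$ and all other entries zero.
\end{itemize}
\end{lemma}
\begin{proof}
Assume first that $F$ is a smooth Morse function. We may take $\mathcal B$ connected. Pull everything back to its universal cover, indicated by a tilde. Then $H_*(\tilde{\mathcal B},\tilde{\mathcal B}_+)\ne0$, because a bounded acyclic complex of free modules over the group ring is contractible. Let $l\le d$ be the lowest degree of nonzero homology. The subbundle $\mathcal X^\circ$ of configurations of distinct points has connected fibers. By the Serre spectral sequence, $H_l(\tilde{\mathcal X}^\circ,\tilde{\mathcal X}^\circ|_{\tilde{\mathcal B}_+})\ne0$. Choose a cycle representing a nonzero class.

The ascending gradient flow commutes with transpositions, so it preserves $\mathcal X^\circ$. The points which flow to critical points with more than $d$ positive Hessian eigenvalues lie in countably many submanifolds of codimension greater than $d$. After a perturbation the cycle misses them. The exit time through $\mathcal B_+$ is continuous where it is finite. As the class is nonzero, some orbit starting on the cycle never exits. It converges to a critical point $p$ satisfying (a). If (b) failed at $p$, the distance to $\{x_i=x_j\}$ would increase along all orbits in $\mathcal X^\circ$ near $p$, so none could converge to $p$.

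In general, mollify $F$ in charts, average over permutations, and make a $C^2$-small perturbation to an invariant Morse function; these are dense by \cite{Was}. The approximations converge to $F$ in $C^1$ and have bounded Hessians. Let $p$ be a limit of the critical points found above. If $F$ were convex along $P$ at $p$, the Hessians of the approximations would be positive on all subspaces near $P$ at all points near $p$. This gives (a).

For (b), suppose that $p$ has $x_i=x_j$ and that $F$ is convex along the space in (b). Take a chart in which the transposition is linear. Near $p$ the approximations are even and strictly convex in the directions of that space. So their critical points near $p$ also have $x_i=x_j$, and violate (b).
\end{proof}

\subsection{A potential estimate}
On a closed manifold $\Si^n$, for small $\ell>0$, put
\[ \|f\|_*=\sup_{y\in\Si}\Big(\ell^{-n}\int_{B_\ell(y)}|f|^2\Big)^{1/2}. \]
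\begin{lemma}\label{L:pot}
If $\Delta\phi=\Div f+f_0$ on $\Si$, then $\|\nabla\phi\|_*\le C(|\log\ell|\,\|f\|_*+\|f_0\|_*)$.
\end{lemma}
\begin{proof}
Represent $\nabla\phi$ on $B_\ell(y)$ by the Green function. The data in $B_{2\ell}(y)$ are handled by the $L^2$ estimate. For the rest use the kernel bounds $C\dist^{-n}$ and $C\dist^{1-n}$, and sum over dyadic annuli.
\end{proof}

\section{The min-max setting}\label{S:block}

\subsection{Blocks}
\begin{definition}
A \emph{block} consists of a family as in Lemma \ref{L:red}, a compact domain with corners $Z\subset\R^k$ on which $a$ is defined, and a Riemannian metric on $Z$ for which $\nabla a$ is transverse to every face. Let $Z_+$ be the union of the faces on which $\nabla a$ points outward. The block is \emph{essential} if $H_*(Z,Z_+)\ne0$.
\end{definition}

The main theorem of the paper is the following. It is proved in Sections \ref{S:F}--\ref{S:reg}.

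\begin{theorem}\label{T:main}
Let $n\ge2$. If $M^{n+1}$ has an essential block, then the conclusion of Theorem \ref{T:B} holds for every positive $c\in C^\infty(M)$.
\end{theorem}

Theorems \ref{T:A} and \ref{T:B} follow by combining it with Theorem \ref{T:block} below.

\begin{remark}
A nondegenerate minimal hypersurface gives an essential block, by Lemma \ref{L:red}(ii) and the Morse lemma. So Theorem \ref{T:B} holds in any dimension $n+1\ge3$ if $M$ contains one.
\end{remark}

\subsection{Existence of essential blocks}
\begin{theorem}\label{T:block}
If $2\le n\le6$, then $M$ has an essential block.
\end{theorem}

The proof draws on the study of least area hypersurfaces by Mazet-Rosenberg \cite{MR} and on Song's treatment of degenerate stable hypersurfaces \cite{SongD}. We use two known results, valid for $2\le n\le6$.

\emph{Compactness} \cite{SS,Sharp}. A sequence of minimal hypersurfaces of bounded area and index subconverges, as varifolds and in Hausdorff distance, to a minimal hypersurface with multiplicity. The convergence is smooth if the multiplicity is one or the sequence is stable. A two-sided limit of higher multiplicity is stable.

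\emph{Allen-Cahn limits} \cite{HT,TW,Gua,Gas}. Consider solutions of $\varepsilon^2\Delta u=u^3-u$, with $\varepsilon\to0$, of Morse index at most one and energy at most $A+o(1)$. The energy is normalized so that the one-dimensional transition $\mathsf H(t)=\tanh(t/\sqrt2)$ has energy one. Along a subsequence, $u\to\pm1$ locally uniformly outside a disjoint union of minimal hypersurfaces of total area at most $A$ and total index at most one.

\begin{proof}[Proof of Theorem \ref{T:block}]
Suppose first that some mean convex domain $U$, possibly $M$, has $H_n(U)\ne0$. Let $\K$ be the set of mod $2$ cycles of least area $A_*$ among those which are nontrivial in $U$. By the regularity theory for minimizers and the maximum principle, $\K$ is a nonempty compact set of minimal hypersurfaces in the interior of $U$. Near $z(\K)$ we have $a\ge A_*$, with equality only on $z(\K)$. For a regular value $A$ slightly above $A_*$, the part $Z$ of $\{a\le A\}$ near $z(\K)$ is compact and has $Z_+=\partial Z$. Its fundamental class makes it essential.

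From now on assume that there is no such $U$. Then every closed connected hypersurface separates $M$, and no minimal hypersurface is strictly stable. If $U\subset B$ are proper mean convex domains with $\partial B\subset\partial U$, then $\partial B$ bounds in $U$, and hence $U=B$. This has two consequences.
\begin{itemize}
\item[(A)] Two proper mean convex domains $B,B'$ cannot cover $M$. Otherwise enlarge them slightly and take $U=B\cap B'$.
\item[(B)] A proper mean convex domain has no unstable minimal hypersurface in its interior. Otherwise obtain $U$ by removing the slab between the graphs of $\pm t\phi$, where $\phi$ is the first eigenfunction and $t$ is small.
\end{itemize}

\medskip
\noindent\textit{Claim 1: either an essential block exists, or every finite disjoint union of stable minimal hypersurfaces lies in the interior of a proper mean convex domain with connected complement.}

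\smallskip
\noindent\textit{Proof of Claim 1:} A stable $\Si$ has a positive Jacobi field. A single function $h$ with $\partial_\nu h>0$ is adapted to $\{\Si\}$, and $\partial_\zeta\Si_\zeta$ at $\Si$ is a positive multiple of that field. So the $\Si_\zeta$ foliate a neighborhood of $\Si$. Continue the foliation in both directions for as long as the leaves are minimal. These leaves are stable, nested and of equal area. By compactness they form a closed interval $\K$, possibly a point, and fill a slab $\mathcal T$.

Apply Lemma \ref{L:red} to $\K$, with one function $h$ increasing across the leaves. Then $z(\K)=[\zeta_-,\zeta_+]$, and the mean curvature of $\Si_\zeta$ has the sign of $a'(\zeta)$. By maximality, $a'$ takes nonzero values arbitrarily close to $z(\K)$ on each side. If $a'(\zeta_1)>0>a'(\zeta_2)$ for some $\zeta_1<\zeta_-$ and $\zeta_2>\zeta_+$, then $[\zeta_1,\zeta_2]$ is an essential block with $Z_+=\emptyset$. Otherwise there are leaves arbitrarily close to $\mathcal T$ which bound a mean convex domain containing $\mathcal T$.

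By the maximum principle, the slabs of disjoint stable hypersurfaces are equal or disjoint. So we may choose the domains to have disjoint connected boundaries. By (A), any two of them are nested or disjoint. Their union is the required domain. \qed

\medskip
We may assume the second alternative of Claim 1.

\medskip
\noindent\textit{Claim 2: there is a minimal hypersurface of index one. If $\{\Om_t\}_{t\in[0,1]}$ is an isotopy of proper domains with $\Om_0$ and $\overline{M\setminus\Om_1}$ mean convex, there is one of area at most $A=\max_t\Area(\partial\Om_t)$.}

\smallskip
\noindent\textit{Proof of Claim 2:} We start with the second statement. By compactness, finitely many domains from Claim 1 serve for all disjoint stable unions of area at most $A$. Let $\mathfrak B$ consist of these, a small ball, $\Om_0$ and $\overline{M\setminus\Om_1}$. For $B\in\mathfrak B$ let $d_B$ be a smooth function, negative inside $B$ and positive outside, which is the signed distance near $\partial B$. Put $b_B=\mathsf H(-d_B/\varepsilon)+\de\varepsilon$. Near $\partial B$,
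\[ -\varepsilon\Delta b_B+\varepsilon^{-1}(b_B^3-b_B)=\mathsf H'\Delta d_B+\de(3\mathsf H^2-1)+O(\varepsilon), \]
and elsewhere the left side tends to $2\de$. So for a small fixed $\de>0$ and all small $\varepsilon$, $b_B$ is a strict supersolution. The open set $O=\bigcup_{B\in\mathfrak B}\{u<b_B\}$ and its negative $-O$ are therefore invariant under the parabolic Allen-Cahn flow. They are disjoint by (A). Placing the profile $\mathsf H$ across $\partial\Om_t$ gives a path from $O$ to $-O$ of energy at most $A+o(1)$.

Add a small generic forcing term to the equation. By the Sard-Smale theorem all stationary solutions become nondegenerate, and $\pm O$ remain invariant. Perturb the path so that it misses the stable manifolds of codimension at least two. By connectedness, the orbit of some point on it never enters $O\cup-O$. This orbit converges to a solution of index at most one outside $O\cup-O$. Letting the forcing tend to zero gives such a solution $u_\varepsilon$ of the original equation, with energy at most $A+o(1)$.

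Suppose that the limit interface is empty or has only stable components. Then it lies in the interior of some $B\in\mathfrak B$ with connected complement. After a change of sign, $u_\varepsilon\to-1$ uniformly outside a slightly smaller domain, and the convergence is exponentially fast by the maximum principle. As $|u_\varepsilon|\le1$, this gives $u_\varepsilon<b_B$, a contradiction. So some component has index one.

For the first statement use instead a path from $-1$ to $1$ with energy bounded independently of $\varepsilon$, as in \cite{Gua}. \qed

\medskip
Let $A_*$ be the infimum of the areas of minimal hypersurfaces of index one, and let $\K$ be the set of those attaining it. By Claim 1 and (B), a stable hypersurface is not a Hausdorff limit of unstable ones. Hence $\K$ is nonempty and smoothly compact. Apply Lemma \ref{L:red} to it.

Near $z(\K)$ the lowest eigenvalue of $D^2a$ is simple and negative; let $\pm e(\zeta)$ be its unit eigenvectors. There the set $\mathcal N=\{da(e)=0\}$ is a smooth hypersurface transverse to $e$. For $y\in\mathcal N$ and small $|t|$, the function $t\mapsto a(y+te(y))$ is strictly concave with its maximum at $0$.

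We show that $a\ge A_*$ on $\mathcal N$ near any $y_0\in z(\K)$. Let $m$ be the velocity of $\Si_{y_0+te}$ at $t=0$. Then $\de^2\Area(m,m)<0$. Since the index is one, we can choose a first eigenfunction $\phi$ with $\int m\phi>0$, and $\de^2\Area$ is negative on the segment from $m$ to $\phi$. So for a small $t_1>0$, the hypersurfaces $\Si_{y_0\pm t_1e}$ are isotopic to the graphs of $\pm t_1\phi$ through hypersurfaces of area less than $A_*$. These two graphs bound mean convex domains on opposite sides. If $y\in\mathcal N$ is close to $y_0$ and $a(y)<A_*$, we can join them through $\Si_{y+te(y)}$, $|t|\le t_1$, keeping the area below $A_*$. This contradicts Claim 2.

If $y\in\mathcal N$ is near $z(\K)$ and $a(y)=A_*$, then $y$ is a critical point of $a$ of index one, so $y\in z(\K)$. Hence for a regular value $A$ of $a|_{\mathcal N}$ slightly above $A_*$, the part $Y$ of $\{a|_{\mathcal N}\le A\}$ near $z(\K)$ is a compact manifold. Put $Z=\{y+te(y):y\in Y,\ |t|\le t_2\}$, with $t_2$ small and with a metric that is locally a product. This is a block, and $Z_+$ is the part over $\partial Y$. So $H_*(Z,Z_+)=H_*(Y,\partial Y)\ne0$.
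\end{proof}

\section{The reduced functional}\label{S:F}

In this section we fix an essential block $Z$ and a positive function $c$, and construct a function of $N$ points on $\Si_\zeta$. It is modeled on
\[ \G(\Om,\lambda,\zeta)=\frac12\int_{\partial\Om}(1+\lambda\cdot h)-\frac12\int_\Om c-\lambda\cdot\zeta-\frac{|\lambda|^2}{2\La}. \]
At a critical point of $\G$ we have $\lambda=0$, and $\partial\Om$ has mean curvature $c$.

\subsection{Two-sheeted graphs}
Write $\Si=\Si_\zeta$ and $\lambda=\lambda(\zeta)+\mu$. From now on we use the metric $g_\zeta$, for which $\Si$ is minimal. The first two terms of $\G$ become $\frac12\int_{\partial\Om}(1+\mu\cdot h)-\frac12\int_\Om c$, after $h$ and $c$ are multiplied by smooth positive factors depending on $\zeta$. We keep the letters $h$ and $c$ for the new functions. All estimates are uniform in $\zeta\in Z$.

Let $(y,t)$ be Fermi coordinates about $\Si$. A pair $u=(m,w)$ describes the region $\{|t-m(y)|\le w(y)\}$. If $\Si$ is one-sided, $m$ is a section of the normal bundle; nothing below depends on the local sign of $t$. On such a region the first two terms of $\G$ have density
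\begin{equation}\label{E:L}
L=1+\mu\cdot h+\tfrac12|\nabla u|^2-\tfrac12Vm^2+m\,\mu\cdot\partial_th-cw+E_2+E_3 .
\end{equation}
Here the coefficients are evaluated at $t=0$, $V=|A_\Si|^2+\operatorname{Ric}(\nu,\nu)$, $E_2=-\frac12Vw^2-(\partial_tc)mw$, and $E_3$ is smooth and vanishes to third order in $(u,\nabla u,\mu)$. Put $\Pi m=\int_\Si m\,\partial_th$. By Lemma \ref{L:red}, the form
\[ \mathcal Q(m)=\int_\Si(|\nabla m|^2-Vm^2)+\La|\Pi m|^2 \]
is positive definite.

The construction has three constants: $K$ large, $\theta\in(0,1)$ small, and $T$ large. They are chosen in this order in Section \ref{S:reg}, and then $N\to\infty$. Constants $C$, and the symbols $O$ and $o$, may depend on all three. Constants $C_K$ depend on $K$ but not on $\theta$ or $T$, and constants $C_*$ depend on none of them. Put
\[ \ell=N^{-1/n},\quad \rho=\theta\ell,\quad \bar\tau=\ell^{n/(n-1)},\quad \bw=\begin{cases}\bar\tau\log N,&n=2,\\ \bar\tau,&n\ge3,\end{cases} \]
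\[ \beta=\tfrac1{8n},\quad \ep=\ell^{4\beta},\quad \de_0=\ell^{1+\beta},\quad \de_1=\ell^{1-\beta}. \]
The numbers $\ell$, $\bar\tau$ and $\bw$ are the expected spacing, neck radius and thickness. Note that $\ell^2\ll\bw\ll\de_0$. Let $\hat L$ be $L$ with $E_2$ and $E_3$ replaced by
\[ \hat E_2=\chi(|u|/\de_0)E_2,\qquad \hat E_3=\chi(|(u,\nabla u,\mu)|/\de_1)E_3 . \]
It is defined for all $u$ and $\mu$. For $j\le2$, the $j$-th derivatives of $\hat E_2$ and $\hat E_3$ in $(u,\nabla u,\mu)$ are bounded by $C_*\de_0^{2-j}$ and $C_*\de_1^{3-j}$, also after differentiation in $y$.

\subsection{Smeared charges}
The upper half of the catenoid of waist $\tau$ is the graph of
\[ \kappa_\tau(r)=\int_\tau^r\big((r'/\tau)^{2n-2}-1\big)^{-1/2}dr',\qquad r=|y|. \]
Its flux is $q(\tau)=|S^{n-1}|\tau^{n-1}$. Let $\Xi(\tau)$ be its area over $\{\tau\le r\le\rho\}$ minus $|B_\rho|$. The first variation formula gives $d\Xi=q\,d(\kappa_\tau(\rho))$. Let $\gamma=\int\eta_\rho G$, where $-\Delta G=\eta_\rho$ in $B_\rho$ and $G=0$ on $\partial B_\rho$. For $\tau$ comparable to $\bar\tau$ we have $\gamma q=O(\ell^2)$ and $\kappa_\tau(\rho)=(c_n+o(1))\bw\tau/\bar\tau$, with $c_n>0$; these relations may be differentiated in $\log\tau$. So we can define $Q$ on $[\bw/4K,4K\bw]$ by
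\begin{equation}\label{E:Q}
Q(\kappa_\tau(\rho)-\gamma q)=\Xi-\tfrac12\gamma q^2,\qquad\text{and then}\qquad Q'(\kappa_\tau(\rho)-\gamma q)=q .
\end{equation}
On this interval $Q''$ is comparable to $\ell^n/\bw$. Extend $Q$ to a smooth convex function on $\R$, affine on each side of $[\bw/5K,5K\bw]$, such that
\begin{equation}\label{E:Qb}
Q''\le C_K\ell^n/\bw,\qquad C_*^{-1}\le\frac{Q'(s)}{\ell^n(\hat s/\bw)^{n-1}}\le C_* .
\end{equation}
Here $\hat s$ is the point of $[\bw/K,K\bw]$ nearest to $s$. We take $K$ so large that $2N\min Q'\le\int_\Si c\le\frac12N\max Q'$.

For $x\in\Si$ let $\eta^x$ be the density on $\Si$ of the measure which is $\eta_\rho\,dy$ in normal coordinates at $x$. Define the local thickness
\[ s(x)=\int_\Si\eta^xw+\frac{c(x)}{2n}\int|y|^2\eta_\rho\,dy . \]

Now work in normal coordinates on $B=B_\rho(x)$, and write $c_0=c(x)$. For $u\in H^1(B)$ let $(t_0,\kappa-c_0\rho^2/2n)$ be the mean of $u$ over $\partial B$. Let $\mathring u$ be $u$ minus this mean, and let $b=(b_m,b_w)$ be the Euclidean harmonic function with the boundary values of $\mathring u$. We consider data in the range
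\begin{equation}\label{E:range}
|t_0|,|\mu|\le2\de_0,\qquad \bw/2K\le\kappa\le2K\bw,\qquad \int_B|\nabla u|^2dy\le2T\ell^{n+2}.
\end{equation}
The \emph{normalized variables} are $\zeta$, $x$, $t_0/\de_0$, $\mu/\de_0$, $\kappa/\bw$ and $\ell^{-1-n/2}\mathring u$, the last with the Dirichlet norm. A function is \emph{negligible} if its $C^{1,1}$ norm in these variables is $O(\ep\ell^{n+2})$.

Define $\tau$ by $\kappa_\tau(\rho)=\kappa$, and put $u^0=(t_0+b_m,\ \kappa+b_w-c_0r^2/2n)$. This pair has the boundary values of $u$, its second component $w^0$ solves $-\Delta w^0=c_0$, and its local thickness at $x$ is $\kappa$. By (\ref{E:Q}), among pairs with these boundary values the convex functional
\[ I^\flat(u)=\int_B\big(\tfrac12|\nabla u|^2-c_0w\big)dy+Q(s(x)) \]
is minimized by $u^0-(0,qG)$. Its minimum is
\[ S^\flat=\Xi(\tau)+\int_B\big(\tfrac12|\nabla u^0|^2-c_0w^0\big)dy . \]

\subsection{Necks}
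We next fill in the same boundary values with a neck. Let $\C$ be the catenoid $\{t=t_0\pm\kappa_\tau(r),\ r\le\rho\}$, with its Euclidean metric. Its normal $\nu$ points out of the region between the sheets. Fix a vector field $X$ along the unit catenoid, invariant under its symmetries, with $X\cdot\nu>0$ and $X=\pm\partial_t$ for $r\ge3$. We use the same vectors at the corresponding points of $\C$. For a function $\varphi$ on $\C$ put
\[ |\varphi|_1^2=|\nabla\varphi|^2+\varphi^2/r^2,\qquad \|\varphi\|_\C^2=\int_\C|\varphi|_1^2 . \]

Evaluate the first two terms of $\G$, inside the cylinder over $B$, on the region bounded by $\{p+\varphi(p)X(p)\}$. The result is a constant plus the integral over $\C$ of a smooth function of $(\varphi/r,\nabla\varphi)$. Multiply the remainder after its quadratic Taylor polynomial by $\chi(|\varphi|_1/\de_1)$. This defines a functional $I$ on $H^1(\C)$, which is the geometric one when $|\varphi|_1<\de_1$.

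The boundary values of $u$ are attained by
\[ \varphi_0=(1-\chi(r/4\tau))(\pm b_m+b_w-c_0r^2/2n), \]
where the sign is that of the sheet. Let $\Theta=\chi(r/\tau)\,y/r$, and let
\[ \mathbb H=\Big\{\psi\in H^1_0(\C):\int_\C\psi\,\Theta=0\Big\}. \]
The constraint keeps the neck centered at $x$. We identify the catenoids for nearby $\tau$ by radial maps which are dilations for $r\le10\tau$ and preserve $y$ for $r\ge20\tau$. This preserves $\mathbb H$.

\begin{proposition}\label{P:neck}
For large $N$ and data in (\ref{E:range}), the function $\psi\mapsto I(\varphi_0+\psi)$ on $\mathbb H$ has a unique critical point with $\|\psi\|_\C\le\ell^{1+n/2}$. If $S$ is the critical value, then
\[ R=S-S^\flat+\int_B\big(\tfrac12|\nabla u|^2-c_0w\big)dy-\int_B\hat L \]
is negligible. If $|\nabla b|\le C\ell$ on $B$, then $\|\psi\|_\C\le C\ell\tau^{n/2}\log^4N$.
\end{proposition}
\begin{proof}
Let $P$ be the integral of $L$ over $B$ at the constant pair $(t_0,0)$. The pair $u-(t_0,0)$ has root mean square $O(\bw)$ on $B$. So (\ref{E:L}) gives
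\[ \int_B\hat L-\int_B\big(\tfrac12|\nabla u|^2-c_0w\big)dy-P=O\big((\ell\bw+\de_1^3)\ell^n\big). \]
The same bound holds for two normalized derivatives. For the term $\hat E_2$, use that it and its $m$-derivatives contain a factor $w$. This quantity is thus negligible, and it remains to treat $S-S^\flat-P$.

Let $\alpha(y,t,p,\mu)$ be the weighted area density of a graph of height $t$ and gradient $p$. For bounded $p$,
\[ \alpha(y,t,p,\mu)=\alpha(y,t,0,\mu)+\sqrt{1+|p|^2}-1+O\big((|y|+|t|+|\mu|)|p|^2\big). \]
Since $\Si$ is minimal, $\partial_t\alpha(y,t,0,\mu)=O(|t|+|\mu|)$. The weighted volume density is $c_0+O(|y|+|t|)$. We use these formulas for $r\ge3\tau$, where $|y|,|t|,|\mu|=O(\ell)$. For $r\le3\tau$ we use only that the weighted area density is Euclidean up to a factor $1+O(\ell)$. Put $\varpi=(\tau/r)^{n-1}$, so that $\int_\C\varpi^2=O(\ell^n\bw)$. Let $\J$ be the second variation of Euclidean area under $\varphi X$. We obtain
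\begin{equation}\label{E:I}
\begin{split}
I(\varphi)={}&P+\Xi-c_0\int_{\tau<r<\rho}\kappa_\tau\,dy+q\,\overline\varphi-\frac{c_0}2\int_\C\varphi+\frac14\J(\varphi,\varphi)\\
&+O(\ell^{n+1}\bw)+\int_\C O(\ell\varpi+\ell^2)|\varphi|_1+\int_\C O(\de_1)|\varphi|_1^2,
\end{split}
\end{equation}
where $\overline\varphi$ is the mean over $\partial\C$. The first error is independent of $\varphi$ and the second is linear in $\varphi$. The integrand of the third is a quadratic form with coefficients $O(\ell)$ plus the cut-off remainder, so its second derivatives in $(\varphi/r,\nabla\varphi)$ are $O(\de_1)$.

These bounds persist under normalized derivatives in the parameters. Indeed, the expansions of the densities hold smoothly in $(\zeta,x)$; a normalized derivative in $t_0$ or $\mu$ carries a factor $\de_0\le\ell$; and one in $\kappa$ changes $\log\tau$ by $O(1)$, the height of $\C$ by $O(\bw)$, and its tangent planes by $O(\varpi)$.

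Substitute $\varphi=\varphi_0+\psi$. Then $\overline\varphi=-c_0\rho^2/2n$, and integration by parts gives
\[ \int_{\tau<r<\rho}\kappa_\tau\,dy=\kappa|B_\rho|-\frac{q\rho^2}{2n}+O(\tau^{n+1}\log N). \]
So the two terms containing $q\rho^2$ cancel. We have $|\varphi_0|_1\le C\ell$ for $r\le\rho/2$, and $\varpi\le C\ell$ for $r\ge\rho/2$. For $r\ge3\tau$ the density of $\J$ differs from the flat Dirichlet density by $O(\varpi^2)|\varphi|_1^2$. Hence, in all terms except $\J(\psi,\psi)$, we may replace $\C$ by two flat copies of $B$, remove the cutoff from $\varphi_0$, and multiply $\psi$ by $1-\chi(r/4\tau)$. The errors are of the kinds in (\ref{E:I}). The terms linear in $\psi$ now cancel, because $-\Delta(\pm b_m+b_w-c_0r^2/2n)=c_0$. Therefore
\[ I(\varphi_0+\psi)=P+S^\flat+\tfrac14\J(\psi,\psi)+\mathcal R . \]
Count $\ell^{-1-n/2}\psi$, in the unit ball, as one more normalized variable. The $C^{1,1}$ norm of $\mathcal R$ is then at most
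\[ C\ell^{n+2}\big(\bw/\ell+\bw^{1/2}+\de_1\big)\le C\ep^2\ell^{n+2}. \]

By Lemma \ref{L:jac}, $\J$ has an inverse on $\mathbb H$ of norm $O(\log^3N)$. The contraction principle gives the critical point $\psi$, whose normalized size and Lipschitz constant are $O(\ep^2\log^3N)$. The derivative of $S-S^\flat-P$ is the partial derivative of $\frac14\J(\psi,\psi)+\mathcal R$ at fixed $\psi$. So $S-S^\flat-P$ is negligible.

If $|\nabla b|\le C\ell$, then $|\varphi_0|_1\le C\ell$ everywhere. At $\psi=0$ we then have $\|D_\psi\mathcal R\|\le C\|\ell\varpi+\ell^2\|_{L^2}\le C\ell\tau^{n/2}\log N$, which gives the last assertion.
\end{proof}

\subsection{The global functional}
Let $x=(x_1,\dots,x_N)\in\Si^N$ be arbitrary and let $u\in H^1(\Si)$. An index $i$ refers to the objects above on $B_i=B_\rho(x_i)$, except that we write $\eta^i=\eta^{x_i}$, $s_i=s(x_i)$ and $q_i=Q'(s_i)$. The neck at $x_i$ is switched on by
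\[ \chi_i=\chi\Big(\frac{|t_{0,i}|}{\de_0}\Big)\chi\Big(\frac{|\mu|}{\de_0}\Big)\chi\Big(\frac{\kappa_i}{K\bw}\Big)\Big(1-\chi\Big(\frac{2K\kappa_i}{\bw}\Big)\Big)\chi\Big(\frac{\int_{B_i}|\nabla u|^2dy}{T\ell^{n+2}}\Big)\prod_{j\ne i}\Big(1-\chi\Big(\frac{\dist(x_i,x_j)}{5\rho}\Big)\Big). \]
If $\chi_i\ne0$, then (\ref{E:range}) holds and no other point is within $5\rho$ of $x_i$.

Let $C_1$ bound $|V|+|D^2\hat E_2|$. By Rellich's theorem and the compactness of $Z$, there are finitely many $h'_j\in C^\infty(M)$ such that $\Pi'u=(\int wh'_j,\int m\,\partial_th'_j)_j\in\R^{k'}$ satisfies
\begin{equation}\label{E:rel}
(C_1+1)\int_\Si|u|^2\le\frac14\int_\Si|\nabla u|^2+|\Pi'u|^2 .
\end{equation}
The number $d=2k+k'$ does not depend on $K,\theta,T$ or $N$. For $\sigma\in\R^k$ and $v\in\R^{k'}$, set $\mu=\La\Pi m+\sigma$ and
\begin{equation}\label{E:F1}
\F=\int_\Si\hat L+\sum_i\big(Q(s_i)+\chi_iR_i\big)-\lambda\cdot\zeta-\frac{|\lambda|^2}{2\La}+\frac12|\Pi'u-v|^2 .
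\end{equation}
If $\chi_i=1$, the ball $B_i$ contributes $S_i+(I_i^\flat-S_i^\flat)$. With $\E=\int(\hat E_2+\hat E_3)+\sum\chi_iR_i$, the definitions of $a$ and $\lambda(\zeta)$ give
\begin{equation}\label{E:F2}
\F=a(\zeta)-\frac{|\sigma|^2}{2\La}+\frac12\mathcal Q(m)+\int_\Si\big(\tfrac12|\nabla w|^2-cw\big)+\sum_iQ(s_i)+\frac12|\Pi'u-v|^2+\E .
\end{equation}

\begin{lemma}\label{L:err}
For large $N$ the following hold for all $u,\sigma,v,x$.
\begin{itemize}
\item[(i)] $D_u\E[\phi]=\int f\cdot\nabla\phi+f_0\cdot\phi$, where $\|f\|_*\le C\ep\ell$ and $\sup|f_0|=o(1)$. The $m$-component of $f_0$ is bounded by $C(\ell^{1+3\beta}+\min(|w|,\de_0))$. Also $|\partial_\sigma\E|\le C\ell^{1+3\beta}$.
\item[(ii)] $D_u^2\F(\phi,\phi)\ge\frac12\|\phi\|^2$, where $\|\phi\|^2=\|\phi\|_{H^1}^2+\sum_iQ''(s_i)(\int\eta^i\phi_w)^2$. If $\chi_i$ vanishes identically nearby, the term with $Q''(s_i)$ may be omitted from both sides.
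\end{itemize}
\end{lemma}
\begin{proof}
The balls with $\chi_i\ne0$ are disjoint, and for fixed $x$ each $\chi_iR_i$ obeys the bounds of Proposition \ref{P:neck}. The means of $\phi$ over $\partial B_i$, over $B_i$, and against $\eta^i$ differ by at most $C\ell^{1-n/2}\|\nabla\phi\|_{L^2(B_i)}$. So on $B_i$ the function $\chi_iR_i$ contributes $O(\ep\ell)$ to $f$ in root mean square. It contributes $O(\ep\ell^2/\de_0)$ and $O(\ep\ell^2/\bw)$ to the two components of $f_0$. Its $\mu$-derivative is $O(\ep\ell^{n+2}/\de_0)$. Together with the bounds on $\hat E_2$ and $\hat E_3$, this gives (i).

Likewise, the second derivative of $\chi_iR_i$ in the direction $\phi$ is bounded by
\[ C\ep\int_{B_i}|\nabla\phi|^2+C\ep\ell^{-2\beta}\Big(\int_{B_i}|\phi|^2+\ell^n|\Pi\phi_m|^2\Big)+C\ep\frac{\ell^{n+2}}{\bw^2}\Big(\int\eta^i\phi_w\Big)^2. \]
Where $\chi_i\ne0$ we have $s_i=\kappa_i+O(\ell^2)$, so $Q''(s_i)\ge\ell^n/C\bw$. The sum of these bounds is thus $o(1)\|\phi\|^2$, and so is the contribution of $\hat E_3$. Now (ii) follows from (\ref{E:rel}).
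\end{proof}

Hence $\F$ has a unique minimizer $u$. The \emph{reduced functional} is
\[ F(\zeta,\sigma,v,x)=\min_u\F . \]
It is invariant under permutations of the $x_i$. We say that a family of diffeomorphisms \emph{transports} $B_i$ if it carries normal coordinates on $B_i$ to normal coordinates at the moving center. When $\zeta$ is fixed, we move the frame by parallel translation.

\begin{proposition}\label{P:F}
$F$ is locally $C^{1,1}$, and the minimizer depends continuously on the parameters. Moreover $\sigma\cdot\partial_\sigma F<0$ when $|\sigma|=1$. There is $v_N>0$ such that $v\cdot\partial_vF>0$ when $|v|=v_N$ and $|\sigma|\le1$.
\end{proposition}
\begin{proof}
Near given parameters, pull $u$ back by diffeomorphisms which transport every $B_i$ whose center is more than $4\rho$ from the other points. The remaining $\chi_i$ vanish nearby. Then $\F$ is jointly $C^{1,1}$ on bounded sets and uniformly convex in $u$, which gives the first sentence. The second follows from Lemma \ref{L:err}(i).

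Let $\F_0=\F-\frac12|\Pi'u-v|^2$. Testing the equation for $u$ with $u$ gives
\[ v\cdot\partial_vF=|v-\Pi'u|^2+D_u\F_0[u]. \]
For fixed $N$, the last term is bounded below and tends to $\infty$ with $\|u\|_{H^1}$. Indeed, the quadratic terms control $m$ and $\nabla w$, and the inequalities $2N\min Q'\le\int c\le\frac12N\max Q'$ control the mean of $w$. If $|v|$ is large, then so is $|v-\Pi'u|$ or $\|u\|_{H^1}$.
\end{proof}

\begin{definition}
A \emph{min-max configuration} is a point $(\zeta,\sigma,v,x)$ at which $F$ is critical in $(\sigma,v,x)$, and at which (a) and (b) of Lemma \ref{L:top} hold for subspaces of $T_x\Si^N$.
\end{definition}

\section{Coulomb equilibria of bounded index}\label{S:eq}

In this section we study the blowups of min-max configurations. Let $\Gamma=\Gamma_\theta$ be the Newtonian potential of $\eta_\theta*\eta_\theta$ on $\R^n$, so that $-\Delta\Gamma=\eta_\theta*\eta_\theta$. It is radial and strictly decreasing, and equals the fundamental solution outside $B_\theta$.

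\begin{definition}\label{D:eq}
Let $q,c,\theta>0$. An \emph{equilibrium} consists of points $x_i\in\R^n$, with repetitions allowed and at most $D$ in any ball of radius $\theta$, and a function $w$ with bounded gradient and
\[ \Delta w=q\sum_i\eta_\theta(\cdot-x_i)-c, \]
such that $W=\eta_\theta*w$ has the following properties:
\begin{itemize}
\item[(E1)] $\nabla W(x_i)=0$ for all $i$;
\item[(E2)] on finitely supported families $\xi=(\xi_i)$ of vectors, the form
\[ \cH(\xi)=\sum_iD^2W(x_i)(\xi_i,\xi_i)+q\sum_{i,j}D^2\Gamma(x_i-x_j)(\xi_i,\xi_j) \]
is not positive definite on any subspace of dimension $d+1$;
\item[(E3)] if $x_i=x_j$ with $i\ne j$, then $D^2W(x_i)$ is not positive definite.
\end{itemize}
\end{definition}

The $i$-th diagonal block of $\cH$ has trace $q\sum_{j\ne i}(\eta_\theta*\eta_\theta)(x_i-x_j)-c\ge-c$.

\begin{proposition}\label{P:eq}
There are positive constants $d_0,C_0$ depending on $n,d$, and $\theta_0$ depending on $n,d,D$, with the following property. Let $\varrho=(q/c)^{1/n}$. Every equilibrium with $\theta\le\theta_0\varrho$ satisfies $|x_i-x_j|\ge d_0\varrho$ for $i\ne j$, and
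\[ |\nabla w(y)|\le C_0\Big(c\varrho+q\max\big(\theta,\inf_i|y-x_i|\big)^{1-n}\Big). \]
\end{proposition}
\begin{proof}
Call an equilibrium \emph{normalized} if $q=1$, $c\le1$, $\theta\le1$, and either $\theta=1$ or the points are $1$-separated. In the separated case no constant below depends on $D$.

\medskip
\noindent\textit{Claim 1: in a normalized equilibrium, $|\nabla w|+|\nabla W|\le C+C\max(\theta,\inf_i|y-x_i|)^{1-n}$.}

\smallskip
\noindent\textit{Proof of Claim 1:} Let $\tilde w=\eta*w$ and $G=\sup|\nabla\tilde w|<\infty$. By Newton's theorem, each of $w-\tilde w$ and $W-\tilde w$ is a constant plus a sum of radial functions centered at the $x_i$. These are supported in unit balls and have gradient at most $C\max(\theta,|y-x_i|)^{1-n}$. So it suffices to bound $G$, and (E1) gives $|\nabla\tilde w(x_i)|\le C$.

Suppose $G\ge2$. Since $|\Delta\tilde w|\le C$, the interior $C^{1,1/2}$ estimate on balls of radius $G$ gives $|\nabla\tilde w|\le CG^{1/2}$ on $\bigcup B_1(x_i)$. Outside this set $\Delta\tilde w=-c$, so $\Delta|\nabla\tilde w|^2\ge2c^2/n$. Apply the maximum principle to $|\nabla\tilde w|^2-\de|y|^2$ and let $\de\to0$. This gives $G\le CG^{1/2}$. \qed

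\medskip
\noindent\textit{Claim 2: there is no sequence of normalized equilibria with $c\to0$ in which two of the points lie in $B_2(0)$.}

\smallskip
\noindent\textit{Proof of Claim 2:} Pass to a subsequence along which $\theta$ and the points converge. The limit is a locally finite family with at least two members. By Claim 1, on each ball the sum of $W$ and the potentials $\Gamma(\cdot-x_j)$ of the nearby points converges smoothly, modulo constants, to a harmonic function. So the blocks of $\cH$ converge. The limit form satisfies (E2), and its diagonal blocks have nonnegative trace.

Suppose that the limit family is infinite. Let $P$ be a maximal subspace on which $\cH$ is positive definite. It is finite dimensional, so it involves only finitely many points. Let $\pi$ be the $\cH$-orthogonal projection to $P$. By maximality, $\cH(\xi)-\cH(\pi\xi)\le0$ for all $\xi$. Take points $x_i,x_j$ far from the origin with $|x_i-x_j|>1$. For $\xi$ supported on these two points, the decay of $D^2\Gamma$ gives
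\[ \cH(\xi)\le\cH(\pi\xi)\le C\big(|x_i|^{-2n}|\xi_i|^2+|x_j|^{-2n}|\xi_j|^2\big). \]
The right side minus $\cH$ is a nonnegative form. Its diagonal blocks have traces at most $C|x_i|^{-2n}$ and $C|x_j|^{-2n}$. By the Cauchy-Schwarz inequality,
\[ |D^2\Gamma(x_i-x_j)|\le C|x_i|^{-n}|x_j|^{-n}. \]
But the left side is at least $C^{-1}(|x_i|+|x_j|)^{-n}$. This is impossible when both points are far away.

So the limit family is finite. The limit of $W+\sum_j\Gamma(\cdot-x_j)$, summed over this family, is an entire harmonic function with bounded gradient. Its gradient is therefore a constant $e$, and (E1) reads $\sum_{j\ne i}\nabla\Gamma(x_i-x_j)=e$. Summing over $i$ gives $e=0$. Pairing with $x_i$ and summing gives
\[ \sum_{i<j}(x_i-x_j)\cdot\nabla\Gamma(x_i-x_j)=0 . \]
As $\Gamma$ is strictly decreasing, all the limit points coincide. In particular $\theta=1$ far along the sequence. At the common point, $D^2W$ converges to a positive multiple of $-D^2\Gamma(0)>0$. Thus $W$ is eventually strictly convex in a fixed neighborhood of that point. By (E1) the two points coincide before passing to the limit, and this contradicts (E3). \qed

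\medskip
Given an equilibrium, let $r=\max(\theta,\inf_{i\ne j}|x_i-x_j|)$. Rescale so that $r=q=1$; then $c$ becomes $(r/\varrho)^n$. By Claim 2, $r\ge d_1\varrho$ with $d_1=d_1(n,d,D)>0$. If $\theta<d_1\varrho$, we are in the separated case, so $r\ge d_0\varrho$ with $d_0=d_0(n,d)\in(0,1]$. Take $\theta_0<\min(d_0,d_1)$. The gradient bound is Claim 1 with $d_0\varrho$ as the unit of length.
\end{proof}

\section{Regularity for min-max configurations}\label{S:reg}

In this section we show that no cutoff is active at a min-max configuration.

\begin{theorem}[Main regularity]\label{T:reg}
There are $K,\theta,T$ such that, for large $N$, every min-max configuration determines a domain $\Om$ with the following properties:
\begin{itemize}
\item[(i)] $\partial\Om$ is smooth and embedded, and $\Om$ is a critical point of $\G(\cdot,\lambda,\zeta)$;
\item[(ii)] the balls $B_i$ are disjoint, $\partial\Om$ is a two-sheeted graph of $C^1$ norm $o(1)$ over their complement, and over each $B_i$ it is a graph over $\C_i$ with $|\varphi|_1=o(1)$;
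\item[(iii)] $\mu=o(1)$, $F-a=o(1)$ and $\partial_\zeta F=-\lambda=da-\mu$.
\end{itemize}
\end{theorem}

\begin{proof}
It suffices to consider an arbitrary sequence of min-max configurations with $N\to\infty$, and we pass to subsequences freely. There are six steps.

\medskip
\noindent\textbf{Step 1:} \textit{Bounding the number of points in a ball of radius $\rho$.}

\noindent\textbf{Step 2:} \textit{Bounding the gradient of $w$.}

\noindent\textbf{Step 3:} \textit{Showing that blowups are equilibria, so that the points are separated.}

\noindent\textbf{Step 4:} \textit{Showing that the thickness is comparable to $\bw$.}

\noindent\textbf{Step 5:} \textit{Removing the cutoffs.}

\noindent\textbf{Step 6:} \textit{Showing that the constraints on the necks exert no force.}
\medskip

We first record the equations. Criticality in $v$ gives $\Pi'u=v$, and criticality in $\sigma$ gives $|\sigma|\le C\ell^{1+3\beta}$. The positivity of $\mathcal Q$ and Lemma \ref{L:err}(i) bound $m$ in $L^2$. Combine this with Lemma \ref{L:pot}, on the double cover if necessary, and with the inequality $\|m\|_*\le\de\|\nabla m\|_*+C_\de\|m\|_{L^2}$. We get
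\begin{equation}\label{E:m}
\|m\|_*+\|\nabla m\|_*+|\mu|\le C\big(\ell^{1+3\beta}+\|\min(|w|,\de_0)\|_*\big)\le C\de_0 .
\end{equation}
By the same two lemmas, $w=w_1+w_2$ with
\begin{equation}\label{E:w}
\Delta w_1=\sum_iq_i\eta^i-c+o(1),\qquad \|\nabla w_2\|_*=o(\ell),
\end{equation}
where the $o(1)$ is uniform on $\Si$. In particular $\sum q_i=\int c+o(1)$.

Call $x_i$ \emph{inactive} if $\chi_i$ vanishes identically near the given $(u,x)$. At fixed $u$, an inactive point enters $\E$ only through the separation factors of boundedly many $\chi_j$. So the first and second derivatives of $\E$ in such points are $o(\ell^{n+1})$ and $o(\ell^n)$, and the mixed derivatives with $u$ are $o(\ell^{n/2})\|\phi\|$.

The second order estimates below persist for all parameters close enough to the given ones, since $u$ varies continuously in $H^1$. They therefore give convexity in the sense of Section \ref{S:not}.

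\subsection*{Step 1}
Let $D_N$ be the largest number of points in a ball of radius $\rho/10$, and suppose $D_N>d+1$. Choose a set $\mathcal I$ of $d+1$ points in such a ball. They are inactive. By (\ref{E:w}), $|\nabla w_1|\le CD_N$.

The kernel $\eta^x(y)$ is a function of $\dist(x,y)$ times a smooth factor $1+O(\dist^2)$. Hence $(\Delta_x-\Delta_y)\eta^x(y)$ is $O(\rho^{-n})$, and its integral in $y$ is zero. The function $w_2$ contributes $o(1)$ to $D^2s$. So for $i\in\mathcal I$,
\[ \Delta s(x_i)=\int\eta^i\Delta w_1+O(\rho D_N)+o(1)\ge C_K^{-1}D_N\theta^{-n}-C_* . \]
Let $\xi_i$ range over an eigendirection for the largest eigenvalue of $D^2s(x_i)$. Since $Q$ is convex, Lemma \ref{L:err}(ii) shows that the second derivative of $\F$ in the direction $(\xi,\phi)$ is at least
\[ \sum_{i\in\mathcal I}q_i\Big(\tfrac1n\Delta s(x_i)|\xi_i|^2-C_*\rho^{-n/2}|\xi_i|\,\|\nabla\phi\|_{L^2}\Big)+\tfrac14\|\phi\|_{H^1}^2-o(\ell^n)|\xi|^2 . \]
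This is at least $(C_K^{-1}D_N-C_K)\theta^{-n}\ell^n|\xi|^2$. If $D_N$ were large, $F$ would be convex along a subspace of dimension $d+1$. Hence every ball of radius $\rho$ contains at most $D=D(K)$ points.

\subsection*{Step 2}
Now $|\Delta w_1|\le C$. We claim that $G=\sup|\nabla w_1|$ is $O(\ell)$. Suppose that $G/\ell\to\infty$. Center at a point where $G$ is attained, divide lengths by $G$, and divide $w_1$ by $G^2$. Modulo constants, $w_1$ converges in $C^1_{loc}$ and weakly in $W^{2,p}_{loc}$ to a function $w_\infty$. It is defined on $\R^n$ or on a closed manifold, and $|\nabla w_\infty|\le1$ with equality at the center.

No points $x_i$ accumulate where $\nabla w_\infty\ne0$. Indeed, such points would be inactive, because $\int_{B_i}|\nabla u|^2\gg\ell^{n+2}$. Criticality would then give $q_i\nabla s(x_i)=o(\ell^{n+1})$, whereas $|\nabla s(x_i)|$ is comparable to $G$. Thus $\Delta w_\infty=-c$ on $\{\nabla w_\infty\ne0\}$. On the complement, $\Delta w_\infty=0$ almost everywhere.

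On a closed manifold $w_\infty$ is then superharmonic and hence constant, which is absurd. On $\R^n$ the limit of $c$ is constant, and $\Delta|\nabla w_\infty|^2\ge2c^2/n>0$ at a maximum of $|\nabla w_\infty|$, which is also absurd. Therefore
\begin{equation}\label{E:grad}
\|\nabla w\|_*+\sup|\nabla s|=O(\ell),\qquad\|w-s\|_*=O(\ell^2).
\end{equation}

\subsection*{Step 3}
Center at arbitrary points of $\Si$. Divide lengths by $\ell$, $u$ by $\ell^2$, and $\F$ and $\|\cdot\|^2$ by $\ell^{n+2}$. By (\ref{E:m})--(\ref{E:grad}), $u$ converges in $H^1_{loc}$, modulo constants, to a pair $(0,w_\infty)$ with bounded gradient. The rescaled $Q''$ is $O(\ell^2/\bw)=o(1)$, so the charges of all points at bounded distance have a common limit $q$. Hence $w_\infty$ solves the equation of Definition \ref{D:eq}. Also $Q\circ s\to qW$ in $C^2_{loc}$ modulo constants.

\medskip
\noindent\textit{Claim: the limit is an equilibrium.}

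\smallskip
\noindent\textit{Proof of Claim:} Move finitely many points from $x_i$ to $x_i+\xi_i$. Let $\Phi_\xi$ be diffeomorphisms as in the proof of Proposition \ref{P:F}, supported in a fixed ball and uniformly smooth in $\xi$. Let $u_*$ be smooth, compactly supported, and equal to $(0,w_\infty)$ near that ball. The quadratic functional
\begin{equation}\label{E:quad}
\frac12\int_{\R^n}|\nabla\phi|^2+q\sum_i\Big(\tfrac12D^2W(x_i)(\xi_i,\xi_i)+\xi_i\cdot\nabla(\eta_\theta*\phi_w)(x_i)\Big)
\end{equation}
is minimized when $\phi_m=0$ and $\phi_w$ is the decaying solution of $\Delta\phi_w=-q\sum\xi_i\cdot\nabla\eta_\theta(\cdot-x_i)$. Its minimum is $\frac q2\cH(\xi)$. Given $\de>0$, choose a smooth compactly supported $\phi_\xi$, linear in $\xi$, within $\de|\xi|$ of this minimizer in the Dirichlet norm. Parametrize the pairs near $u$ by
\[ u(\xi,\psi)=u_*+\phi_\xi+(u-u_*+\psi)\circ\Phi_\xi^{-1}, \]
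and expand $\F$ at $(\xi,\psi)=0$.

Consider first the terms of (\ref{E:F2}) other than $\int(\frac12|\nabla u|^2-cw)+\sum Q(s_i)$. They contribute $o(1)$ to the first derivative in $\xi$, and $o(1)(|\xi|^2+|\xi|\|\psi\|)$ to the second derivatives involving $\xi$. For $\E$, change variables by $\Phi_\xi$, after which only smooth functions are composed with $\Phi_\xi$; then use Proposition \ref{P:neck}, Step 1, and the bounds on $\hat E_2,\hat E_3$. For the other terms use (\ref{E:m}) and $\Pi'u=v$.

For the main terms we use three facts: $u-u_*$ is a constant plus $o(1)$ in $H^1$ on the support of $\Phi_\xi$; the rescaled $Q''$ is $o(1)$; and $w_\infty$ solves the limit equation. By the last fact, the terms linear in $\phi_\xi+\psi\circ\Phi_\xi^{-1}$ cancel in the limit when the points are held fixed. So the first derivative in $\xi$ tends to $q\sum\nabla W(x_i)\cdot\xi_i$. Up to errors as above, the second derivatives involving $\xi$ are those of (\ref{E:quad}) with $\phi=\phi_\xi+\psi$.

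This proves (E1). The mixed second derivative is at most $(\de+o(1))|\xi|\|\psi\|$, and Lemma \ref{L:err}(ii) absorbs it. Hence, near the given parameters,
\[ D^2F(\xi,\xi)\ge q\cH(\xi)-(C\de+o(1))|\xi|^2 . \]
As $\de$ is arbitrary, (a) gives (E2).

For (E3), suppose that $x_i$ and $x_j$ have the same limit and that $D^2W>0$ there. Both points are inactive. At fixed $u$, $\E$ is symmetric in them and has second derivatives $o(1)$. Criticality therefore gives $\nabla(Q\circ s)(x_i)-\nabla(Q\circ s)(x_j)=o(1)|x_i-x_j|$, which forces $x_i=x_j$ for large $N$. For $\xi_j=-\xi_i$ we have $\cH(\xi)=2D^2W(\xi_i,\xi_i)$, so this contradicts (b). \qed

\medskip
Put $\varrho(y)=(Q'(s(y))/c(y))^{1/n}$. It lies between $\ell/C_K$ and $C_K\ell$, and changes by a factor $1+o(1)$ over distances $O(\ell)$. We now fix $\theta=\theta(K)$ so small that always $\rho\le\min(\theta_0,d_0/80)\varrho$. Let $r_i=d_0\varrho(x_i)/8\ge10\rho$. Proposition \ref{P:eq} applies to every blowup. So for large $N$ the balls $B_{2r_i}(x_i)$ are disjoint, and for every $y$, with $\varrho=\varrho(y)$,
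\begin{equation}\label{E:stress}
\int_{B_\varrho(y)\setminus\bigcup B_{r_i}(x_i)}|\nabla w|^2+\varrho\int_{B_\varrho(y)}|\nabla w|\le C_*\varrho^{n+2}.
\end{equation}
Also $\ell^{-n-2}\int_{B_i}|\nabla u|^2$ is bounded in terms of $K$ and $\theta$ alone. We fix $T$ to be twice that bound. The last two kinds of factors in $\chi_i$ are then identically one near our configuration.

\subsection*{Step 4}
We prove that
\begin{equation}\label{E:thick}
\bw/C_*\le s\le C_*\bw\quad\text{on }\Si .
\end{equation}
The essential point is that $C_*$ does not depend on $K$.

Let $Y$ be a vector field on $\Si$. On $B_{r_i}(x_i)$ replace it by the velocity of the normal coordinates at $x_i$ when $x_i$ moves with velocity $Y(x_i)$, and interpolate in $B_{2r_i}(x_i)$. The new field $\tilde Y$ has $|\nabla\tilde Y|\le C_*\|Y\|_{C^1}$ and $|\tilde Y-Y|\le C_*\varrho\|Y\|_{C^1}$. On $B_{r_i}(x_i)$ it has $|\nabla\tilde Y|=o(1)\|Y\|_{C^1}$. Move $u$ and $x$ together with velocity $\tilde Y$, transporting the $B_i$, and adjust $\sigma$ to keep $\mu$ fixed. The derivative of $\F$ is zero.

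The term $-\int cw$ has derivative $\int c\tilde Y\cdot\nabla w$. The Dirichlet energy of $w$ has derivative bounded by $C_*\int|\nabla\tilde Y||\nabla w|^2$. Each $s_i$ changes only through $c(x_i)$, at a rate at most $C_*\rho^2|Y|$. All other terms contribute $o(\ell^2)\|Y\|_{C^1}$ per unit volume, by (\ref{E:m}) and Proposition \ref{P:neck}. With (\ref{E:stress}) we obtain
\begin{equation}\label{E:virial}
\Big|\int_\Si cY\cdot\nabla w\Big|\le C_*\|Y\|_{C^1}\int_U\varrho^2,
\end{equation}
where $U$ is the $C_K\ell$-neighborhood of the support of $Y$.

Let $s_0\ge0$ be the least constant with $s+s_0\ge\bw/K$ on $\Si$. Then $s+s_0\ge\hat s$, and for large $N$
\begin{equation}\label{E:log}
\varrho^2\le C_*(s+s_0)/\log N .
\end{equation}
For $n=2$ this follows from (\ref{E:Qb}). For $n\ge3$ it holds because $\ell^2\log N=o(\bw)$.

Fix $y\in\Si$. Let $\omega_r$ be the density on $\Si$ of the measure $\eta_{2r}\,dy$ in normal coordinates at $y$. It is supported in $B_r(y)$ and is at least $r^{-n}/C_*$ on $B_{r/2}(y)$. Put $p(r)=\int\omega_r(w+s_0)$, and let $\bar p$ be the mean of $w+s_0$ on $\Si$. By (\ref{E:grad}), for $r\ge\ell$ these quantities change by a factor $1+o(1)$ if $w$ is replaced by $s$. In particular they are positive.

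There is a radial field $Y$ supported in $B_{2r}(y)$ with $\Div(cY)=\omega_r-\omega_{2r}$ and $\|Y\|_{C^1}\le C_*r^{-n}$. So (\ref{E:virial}) and (\ref{E:log}) give
\[ |p(r)-p(2r)|\le C_*p(8r)/\log N\qquad\text{for }C_K\ell\le r\le r_0, \]
where $r_0$ is a small fixed radius. Solving $\Div(cY)=\omega_r-|\Si|^{-1}$ on $\Si$ gives in the same way $|p(r)-\bar p|\le C_*\bar p/\log N$ for $r_0\le r\le8r_0$. By downward induction, $|p(r)/p(2r)-1|\le C_*/\log N$ for all $r=2^{-j}r_0\ge C_K\ell$; the inductive hypothesis is used only through $p(8r)\le4p(2r)$. There are at most $\log N$ such scales, and at the last one $p(r)=(1+o(1))(s(y)+s_0)$. Hence
\[ \max(s+s_0)\le C_*\min(s+s_0). \]

Since $\sum q_i=\int c+o(1)$, (\ref{E:Qb}) gives indices with $\hat s_i\ge\bw/C_*$ and $\hat s_j\le C_*\bw$. If $K$ is large compared with $C_*$, the same inequalities hold for $s_i$ and $s_j$. The first then gives $\min(s+s_0)>\bw/K$, so $s_0=0$, and (\ref{E:thick}) follows. We now fix $K$ large enough for this argument and at least twice the constant in (\ref{E:thick}).

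\subsection*{Step 5}
By (\ref{E:thick}) and (\ref{E:grad}), $\|w\|_*=O(\bw)=o(\de_0)$. So the left side of (\ref{E:m}) is $o(\de_0)$. Hence every $\chi_i$ is identically one near our configuration, and there
\begin{equation}\label{E:F3}
\F=\int_{\Si\setminus\bigcup B_i}\hat L+\sum_iS_i-\lambda\cdot\zeta-\frac{|\lambda|^2}{2\La}+\sum_i(I_i^\flat-S_i^\flat)+\frac12|\Pi'u-v|^2 .
\end{equation}
From now on we use $\mu$ as a variable in place of $\sigma$; then $\F$ is critical in $(u,\mu,v,x)$. Varying $u$ inside $B_i$ shows that $u$ minimizes $I_i^\flat$. So the last two terms of (\ref{E:F3}), which are nonnegative, vanish together with their first derivatives.

The equations for $u$ outside the balls, and for $\varphi=\varphi_0+\psi$ on $\C_i$, are smooth linear elliptic equations up to a term in divergence form whose Lipschitz constant in the gradient is $o(1)$. Difference quotients and the Calder\'on-Zygmund estimate give scale invariant interior $W^{2,p}$ bounds, and hence $C^{1,\alpha}$ bounds. The equation on $\C_i$ contains a Lagrange multiplier $\mathbf a_i\cdot\Theta$, with $\mathbf a_i\in\R^n$. Testing with $\Theta$ gives $\tau|\mathbf a_i|\le C(\ell+\tau^{-n/2}\|\psi\|_\C)$. We obtain $|\nabla u|\le C\ell$ outside the balls $B_{3\rho/2}(x_i)$, and
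\begin{equation}\label{E:phi}
|\varphi|_1\le C\big(\ell+r^{-n/2}\|\psi\|_\C\big)\qquad\text{for }r\le3\rho/4 .
\end{equation}

Next consider the annulus $\rho/2<r<2\rho$ about $x_i$. Let $u^\sharp$ be the pair which is $u$ outside $B_i$ and describes the two sheets of the neck inside. Variations with mean zero on $\partial B_i$ leave $t_0$ and $\tau$ unchanged. So $u^\sharp$ solves the Euler-Lagrange system of the cut-off densities, up to a constant source on $\partial B_i$. Testing with a radial function shows that the density of this source is $O(\ell)$.

Consider the system without cutoffs, with the same source and the same values on the boundary of the annulus. After rescaling as in Step 3, it is an $o(1)$ perturbation of a Poisson equation with bounded data. By the contraction principle it has a solution which is $C^{1,\alpha}$ up to each side of $\partial B_i$ and has gradient $O(\ell)$ before rescaling. No cutoff is active on this solution. The cut-off functional is strictly convex on the annulus, so this solution is $u^\sharp$.

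In particular $|\nabla b|\le C\ell$ on $B_i$. The last part of Proposition \ref{P:neck} and (\ref{E:phi}) now give
\[ |\varphi|_1\le C\ell\log^4N=o(\de_1),\qquad|\varphi|\le C\ell r+o(\tau)\qquad\text{on }\C_i . \]
Outside the balls, $|\nabla u|\le C\ell$ and $|u|=o(\de_0)$. Thus no cutoff is active anywhere. Moreover $w=s+O(\ell^2)>0$ outside the balls, and $|\varphi|=o(\kappa_\tau(r))$ for $2\tau\le r\le\rho$. So the graphs and necks form an embedded hypersurface as in (ii). It bounds a region $\Om$, and it is $C^{1,\alpha}$ except possibly for corners along the two spheres over each $\partial B_i$.

\subsection*{Step 6}
The first derivatives of $S_i$ can be computed at fixed $\psi$. So along variations of the parameters, and piecewise $C^{1,\alpha}$ variations of $u$, the derivative of $\F$ is that of $\G(\Om,\lambda,\zeta)$. By Step 5, if $\partial\Om$ moves with velocity $Y$ and $\lambda,\zeta$ are fixed, this derivative is
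\begin{equation}\label{E:force}
\sum_i\Big(\int_{\C_i}(\mathbf a_i\cdot\Theta)\frac{Y\cdot\nu}{X\cdot\nu}+\sum_\pm\int_{\partial B_i}\mathbf f_i^\pm\cdot Y\Big).
\end{equation}
Here $\nu$ is the Euclidean normal of the neck, and $\mathbf f_i^\pm$ is a positive multiple of the sum of the two unit conormals at the corner. The vertical component of $\mathbf f_i^\pm$ is constant; let $p_i^\pm$ be its integral. The two conormals are nearly opposite and have slope $O(\ell)$. So the horizontal part of $\mathbf f_i^\pm$ is at most $C\ell$ times its vertical part.

Fix $i$. Add a constant to $m$, or to $w$, near $B_i$. The corners move vertically with unit speed, and the waist moves with bounded speed. Since (\ref{E:force}) vanishes in both cases, $|p_i^+|+|p_i^-|\le C|\mathbf a_i|\tau^n$.

Suppose $\mathbf a_i\ne0$, and move $x_i$ in the direction $e=\mathbf a_i/|\mathbf a_i|$, transporting $B_i$. At the corners $Y$ is horizontal. On the support of $\Theta$ we have $Y=e+o(1)$, so up to $o(1)$ the function $Y\cdot\nu$ is a negative multiple of $e\cdot y/r$. Therefore
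\[ |\mathbf a_i|\tau^n\le C\ell(|p_i^+|+|p_i^-|)\le C\ell|\mathbf a_i|\tau^n, \]
a contradiction. Hence $\mathbf a_i=0$ and $\mathbf f_i^\pm=0$. So $\partial\Om$ is a $C^{1,\alpha}$ weak solution, and it is smooth by elliptic regularity. This proves (i).

Now $\G$ is stationary in $\Om$, and by criticality in $\mu$ it is also stationary in $\lambda$. When $\zeta$ varies, only the explicit term $-\lambda\cdot\zeta$ contributes, so $\partial_\zeta F=-\lambda$. Finally, every term of (\ref{E:F2}) other than $a(\zeta)$ is $o(1)$, by the estimates above and because $Q(s_i)=O(\ell^n\bw)$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\mathcal B=Z\times\{|\sigma|\le1\}\times\{|v|\le v_N\}$, which has dimension $d$. Let $\mathcal B_+$ be the set where $\zeta\in Z_+$ or $|v|=v_N$. By the K\"unneth formula, $H_*(\mathcal B,\mathcal B_+)\ne0$. Give the bundle with fibers $\Si_\zeta^N$ an invariant metric for which the projection to the Riemannian product $\mathcal B$ is a Riemannian submersion.

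Fix a smooth $\alpha_0:Z\to[0,1]$ which is $1$ near the critical set of $a$ and $0$ near $\partial Z$. For $\ep_N\in(0,1)$ put
\[ \alpha=\alpha_0+\ep_N(1-\alpha_0)>0,\qquad\tilde F=a+\alpha(\zeta)(F-a). \]
If $\ep_N$ is small enough, the gradient of $\tilde F$ crosses the faces over $\partial Z$ in the same direction as $\nabla a$. Proposition \ref{P:F} handles the other faces. So Lemma \ref{L:top} gives a critical point of $\tilde F$. Since $\alpha>0$ and $\alpha$ depends only on $\zeta$, this point is a min-max configuration for $F$. By Theorem \ref{T:reg}(iii),
\[ 0=\partial_\zeta\tilde F=da-\alpha\mu+(F-a)\,d\alpha=da+o(1). \]
Thus $\zeta$ approaches the critical set of $a$ as $N\to\infty$. For large $N$ we then have $\alpha=1$ near $\zeta$, so $\lambda=-\partial_\zeta F=0$. By Theorem \ref{T:reg}(i), the boundary of $\Om_N=\Om$ has mean curvature $c$, for the original metric and the original function $c$.

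The remaining assertions follow from Theorem \ref{T:reg}(ii). The hypersurface $\partial\Om_N$ is connected, and cutting it along its $N$ waists leaves at most two components. So its first Betti number is at least $N-1$. The volume of $\Om_N$ is $O(\bw)$. For each fixed $R$, the parts of the necks with $r\le R\tau$ have total area $O(N\bar\tau^n)=o(1)$, and elsewhere the slopes are at most $CR^{1-n}+o(1)$. Along a subsequence $\zeta$ converges to a critical point $\zeta_\infty$ of $a$. Then $\partial\Om_N$ converges to the minimal hypersurface $\Si_{\zeta_\infty}$ with multiplicity two.
\end{proof}

\appendix
\section{The Jacobi form of a truncated catenoid}

\begin{lemma}\label{L:jac}
The form $\J$ is nondegenerate on $(\mathbb H,\|\cdot\|_\C)$, and its inverse has norm $O(\log^3N)$.
\end{lemma}
\begin{proof}
Scale so that $\tau=1$, and replace $\psi$ by $(X\cdot\nu)\psi$. Then $\J=\int|\nabla\psi|^2-|A|^2\psi^2$ with $|A|^2=n(n-1)r^{-2n}$. Since $|A|^2\le Cr^{-2}$, a bound $\J\ge\de\int\psi^2/r^2$ with $\de\le1$ implies $\J\ge C^{-1}\de\|\psi\|_\C^2$. Let $s\in[-s_1,s_1]$ be arclength on a meridian, so that $r$ is comparable to $1+|s|$. On spherical harmonics of degree $j$, the form is
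\[ \J_j(f)=\int\big(f'^2+j(j+n-2)r^{-2}f^2-|A|^2f^2\big)r^{n-1}ds . \]

For $j=1$, horizontal translations give the positive solution $r^{1-n}$. Writing $f=r^{1-n}\phi$, we get $\J_1(f)=\int\phi'^2r^{1-n}ds\ge0$. The constraint defining $\mathbb H$ makes $\phi$ vanish somewhere in $\{r\le2\}$. Hardy's inequality then gives $\J_1(f)\ge C^{-1}\int f^2r^{n-3}ds$. For $j\ge2$ we have $\J_j(f)\ge\J_1(f)+(n+1)\int f^2r^{n-3}ds$.

For $j=0$, vertical translation gives an odd solution $f_o$, comparable to $\min(s,1)$ for $s>0$. Dilation gives an even solution $f_e$, with $f_e(0)=-1$ and $C^{-1}\le f_e(s_1)\le C\log N$. If $f(0)=0$, write $f=f_o\phi$ on each half. Since $\phi(\pm s_1)=0$, Hardy's inequality gives
\[ \J_0(f)=\int f_o^2\phi'^2r^{n-1}ds\ge\frac1{C\log^2N}\int f^2r^{n-3}ds . \]
The $\J_0$-orthogonal complement of $\{f(0)=0\}$ is spanned by the even function $f_*$ which equals $f_e(s_1)f_o/f_o(s_1)-f_e$ for $s\ge0$. We have $\J_0(f_*)=-2f_*'(0+)\le-C^{-1}$. Also $|f_*|\le C\log N$, $|f_*'|\le Cr^{1-n}\log N$ and $f_*(s_1)=0$, so $\|f_*\|_\C^2\le C\log^3N$.

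Thus $\mathbb H$ is the $\J$-orthogonal sum of two subspaces on which $\pm\J\ge\|\cdot\|_\C^2/(C\log^3N)$. Testing $\psi_++\psi_-$ against $\psi_+-\psi_-$ gives the lemma.
\end{proof}

\end{document}
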